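\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Proposition]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\bB}{{\bf B}}\newcommand{\bG}{{\bf G}}\newcommand{\bP}{{\bf P}}
\newcommand{\bQ}{{\bf Q}}\newcommand{\bS}{{\bf S}}\newcommand{\bT}{{\bf T}}
\newcommand{\frg}{{\mathfrak g}}\newcommand{\frn}{{\mathfrak n}}
\newcommand{\frp}{{\mathfrak p}}\newcommand{\frX}{{\mathfrak X}}
\newcommand{\cE}{{\mathcal E}}\newcommand{\cF}{{\mathcal F}}
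\newcommand{\cL}{{\mathcal L}}\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\Oa}{\cO_{\rm alg}}
\newcommand{\ad}{{\rm ad}}

\begin{document}

\title[The coherent cohomology of period domains]{The Jordan-H\"older series of the coherent cohomology of $p$-adic period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cohomology of an equivariant vector bundle on the period domain of a basic isocrystal is dual to a strongly admissible locally analytic representation of finite length, and we compute its composition factors with their multiplicities in every degree. The reductive group, the flag variety and the bundle are arbitrary, apart from the usual exclusion of $p=2,3$ for certain root systems. On the way we identify the local cohomology along a compact family of Schubert varieties with a value of the Orlik-Strauch functor.
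\end{abstract}

\maketitle

\section{Introduction}

The period domains of Rapoport and Zink \cite{RZ} are the open subsets of $p$-adic flag varieties which parametrize weakly admissible filtrations on an isocrystal. Their compactly supported $\ell$-adic cohomology is known \cite{SS,O1,DOR}, and there is a $p$-adic \'etale counterpart \cite{CDHN}. This paper concerns their cohomology with coefficients in an equivariant vector bundle. We determine its Jordan-H\"older factors for all basic isocrystals.

The problem has been treated in two situations. The first one is the Drinfeld half space, where only $H^0$ occurs. After work of Morita \cite{Mo} and of Schneider and Teitelbaum \cite{ST1}, Orlik \cite{O2} described the sections of every equivariant bundle on it. Finer results are due to Orlik and Strauch \cite{OSt} and to Breuil and Qian \cite{BQ}. The second one was considered by Spenke \cite{Sp}. There the group is split, the isocrystal is trivial, the flag variety is complete and the coefficients are line bundles attached to dominant weights. He computes the cohomology by a complex of locally analytic representations and extracts composition factors in examples. For general period domains, which are neither Stein nor proper, it seems that not even the admissibility of the cohomology was known.

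Let $\bG$ be a connected reductive group over $\Qp$ and $G=\bG(\Qp)$. Choose a maximal split torus, a maximal torus and a minimal parabolic subgroup $\bS\subset\bT\subset\bP_\emptyset$. Let $\Delta$ be the set of relative simple roots, and let $\bP_I$, $I\subset\Delta$, be the standard parabolic subgroups. Over a large finite extension $K$ of $\Qp$ we fix a Borel subgroup with $\bT_K\subset\bB\subset\bP_{\emptyset,K}$, and we denote by $W$ the absolute Weyl group. A dominant cocharacter $\mu$ of $\bT_K$ defines a parabolic subgroup $\bQ\supset\bB$ and a flag variety $X=\bG_K/\bQ$, with Schubert cells $C_w=\bB w\bQ/\bQ$. Put $d=\dim X$. For $\alpha\in\Delta$, let $\varpi_\alpha$ be the sum of the fundamental weights of those absolute simple roots which restrict to $\alpha$. We set
$$I(w)=\{\alpha\in\Delta\mid\langle w\mu,\varpi_\alpha\rangle\le0\},\qquad Y_I=\bigcup_{I(w)\subset I}C_w,\qquad Z_I=\bigcup_{I(w)=I}C_w .$$
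The function $w\mapsto\langle w\mu,\varpi_\alpha\rangle$ decreases along the Bruhat order and is left invariant under the Weyl group of $\bP_{\Delta\setminus\{\alpha\}}$. So $Y_I$ is closed and $\bP_I$-stable, and $Z_I$ is locally closed and $\bP_\emptyset$-stable. The period domain is the open subspace
$$\cX=X^\ad\setminus\bigcup_{I\subsetneq\Delta}\,\bigcup_{g\in G}gY_I^\ad$$
of the adic space $X^\ad$. By Totaro's criterion \cite{To}, \cite[Ch.~9]{DOR}, every non-empty weakly admissible locus attached to a basic element $b$ has this form, with $\bG$ the inner form $J_b$. Groups over finite extensions of $\Qp$ are included by restriction of scalars.

Our method comes from the paper \cite{OSc} of Orlik and Schraen on the locally analytic Steinberg representation. They resolve it by a Tits complex whose terms are values of the functors $\cF^G_P$ of \cite{OSt}, and they separate the simple objects $\cF^G_{P_I}(L(\lambda),v^{P_I}_{P_J})$ by a Jacquet functor. Such an object is then visible only in the terms indexed by subsets of $J$. What survives of these terms is the part of the BGG complex formed by the Weyl group elements with support $J$. We perform this cancellation on Orlik's fundamental complex \cite{O1}, which is a Tits complex of sheaves on $X^\ad$. The set $I(w)$ takes the place of the support of $w$. Since the cancellation happens before cohomology is taken, we obtain each degree separately, without knowing the differentials of any spectral sequence.

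Here is the result. The notation for the simple objects is recalled in Section 2.

\medskip
\noindent{\bf Theorem:}\footnote{As in \cite{OSt,OSc,AH} we assume $p>2$ if the absolute root system has a component of type $B$, $C$ or $F_4$, and $p>3$ if it has one of type $G_2$. This enters only through the irreducibility theorem quoted in Section 2.} {\it Let $E$ be a $\bG_K$-equivariant vector bundle on $X$ and let $i\ge0$. Then $H^i(\cX,E)$ is a Fr\'echet space, and its strong dual is a strongly admissible locally analytic $G$-representation of finite length. All its composition factors have the form $\cF^G_{P_I}(L(\lambda),v^{P_I}_{P_J})$, with $P_I$ maximal for $L(\lambda)$ and $J\subset I$. This representation occurs exactly
$$\big[\,H^{\,i+|\Delta\setminus J|}_{Z_J}(X,E):L(\lambda)\,\big]$$
times, where $H^\ast_{Z_J}(X,E)$ is the algebraic local cohomology, an object of the category $\cO$.}

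\medskip
The modules $H^\ast_{Z_J}(X,E)$ are computed by a finite Cousin complex. From this we derive a formula in terms of Kazhdan-Lusztig multiplicities, a sharp vanishing theorem, and the composition factors of the de Rham cohomology. The element $b$ has to be basic: for the ordinary isocrystal of rank two the period domain is an affine line with the action of a torus, and its space of functions has infinite length. We make no claim about the admissible locus when it is smaller than $\cX$.

The use of the fundamental complex for coherent cohomology goes back to \cite{O2} and is also the starting point of \cite{Sp}. The analytic input needed in our generality is Theorem \ref{comparison}, which holds for arbitrarily singular subvarieties. Its proof uses Bernstein-Sato polynomials in the manner of Bitoun and Bode \cite{BB}, and a completion argument familiar from $p$-adic Beilinson-Bernstein theory \cite{AW}.

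\medskip
{\it Notation:} The field $K$ splits $\bT$ and is large enough for the results of \cite{AH} to apply. Its ring of integers is $O_K$. Bold letters denote algebraic groups, plain letters their $\Qp$-points and Gothic letters their Lie algebras. The enveloping algebra $U(\frg)$ and the distribution algebras $D(H)$ have coefficients in $K$, and $V'$ is the strong dual of $V$. For a locally closed subset $A$ of a topological space, $K_A$ is the constant sheaf on $A$ extended by zero. For coadmissible modules we refer to \cite{ST2}. Among all $D(H)$-modules they are stable under kernels and cokernels \cite[\S3]{ST2}. They are also stable under extensions, by the flatness of the Banach completions and the five lemma.

\section{The functors $\cF^G_P$ and their simple values}

This section collects what we need about the functors $\cF^G_P$. Since the groups $J_b$ are rarely split, we also extend the separation of simple objects in \cite[\S3]{OSc} to arbitrary $\bG$.

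Let $\bP$ be a standard parabolic subgroup with Levi factor $L_P$. We write $\Oa^\frp$ for the category of finitely generated $U(\frg)$-modules with an algebraic action of $\bP_K$ which is compatible with the adjoint action and whose derivative is the given action of $\frp$. It is a full subcategory of the category $\cO$, stable under subquotients. Its simple objects are the highest weight modules $L(\lambda)$ with $\lambda\in X^\ast(\bT_K)$ dominant for $L_P$. For $L(\lambda)\in\Oa^{\frp_\emptyset}$, let $I_\lambda$ be the largest subset $I\subset\Delta$ with $L(\lambda)\in\Oa^{\frp_I}$. One says that $P_{I_\lambda}$ is maximal for $L(\lambda)$.

Let $G_0\subset G$ be a special maximal compact subgroup in good position with respect to $\bS$. Then $G=G_0P_\emptyset$, and $G_0$ contains representatives of the relative Weyl group. Put $P_0=P\cap G_0$.

To $M\in\Oa^\frp$ and a smooth admissible $L_P$-representation $V$ there is attached an admissible locally analytic $G$-representation $\cF^G_P(M,V)$. This is done in \cite{OSt} for split groups and in \cite[\S2 and Appendix]{AH} in general. If $M$ is generated by a finite-dimensional $\bP$-stable subspace $R$, it is the subspace of $\Ind_P^G(R'\otimes V)$ cut out by the kernel of $U(\frg)\otimes_{U(\frp)}R\to M$. For trivial $V$ we have
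$$\cF^G_P(M)'=D(G)\otimes_{U(\frg,P)}M=D(G_0)\otimes_{U(\frg,P_0)}M,$$
where $U(\frg,P)$ is the subalgebra generated by $U(\frg)$ and $D(P)$. We use the following results of loc.\ cit.
\begin{itemize}
\item The functor $\cF^G_P$ is exact in each variable.
\item For $P\subset P'$ and $M\in\Oa^{\frp'}$ one has $\cF^G_P(M,V)\simeq\cF^G_{P'}(M,i^{P'}_P(V))$, where $i^{P'}_P$ denotes smooth induction.
\item If $M$ is simple, $P$ is maximal for $M$ and $V$ is irreducible, then $\cF^G_P(M,V)$ is topologically irreducible.
\end{itemize}
For $I\subset I'$, the composition factors of $i^{P_{I'}}_{P_I}({\bf 1})$ are the generalized Steinberg representations $v^{P_{I'}}_{P_J}$ with $I\subset J\subset I'$, each occurring once. Their Jacquet modules for $P_\emptyset$ are non-zero, and that of $i^{P_{I'}}_{P_\emptyset}({\bf 1})$ is a sum of distinct $\mathbb Q$-valued characters \cite[X.3, X.4]{BW}. For $J\subset I_\lambda$ we abbreviate
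$$S(\lambda,J)=\cF^G_{P_{I_\lambda}}\big(L(\lambda),v^{P_{I_\lambda}}_{P_J}\big).$$

Next we describe $\cF^G_P(M)'$ by Banach spaces. Let $\frg_0\subset\frg$ be the Lie algebra of the parahoric group scheme belonging to $G_0$. It is a $G_0$-stable Lie lattice and the sum of its $\bS$-weight spaces. Let $U_n^\circ\subset U(\frg)$ be the $O_K$-algebra generated by $p^n\frg_0$, and let $U_n$ be its $p$-adic completion with $p$ inverted. As $U_n^\circ$ is noetherian, $U_n$ is flat over $U(\frg)$.

The index $n$ will always be large. Then $G_n=\exp(p^{n+2}\frg_0)$ is an open normal subgroup of $G_0$, and the exponential series gives a homomorphism $D(G_n)\to U_n$. For a finitely generated $U(\frg)$-module $M$ put $M_n=U_n\otimes_{U(\frg)}M$. If $M\in\Oa^\frp$, this is a locally analytic Banach representation of $H_n=G_nP_0$, where $G_n$ acts through $U_n$ and $P_0$ acts diagonally. As in \cite[\S3]{OSc} we have
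\begin{equation}\label{limit}
\cF^G_P(M)'\ \simeq\ \varprojlim_n\ \bigoplus_{g\in G_0/H_n}\delta_g\otimes M_n .
\end{equation}
Indeed, the transition maps have dense image, so $\varprojlim^1$ vanishes and the right hand side is exact in $M$. It is therefore enough to take $M=U(\frg)\otimes_{U(\frp)}R$ with $\dim R<\infty$. In this case the projective system is interlaced with the duals of the spaces of those functions in $\Ind^G_P(R')$ which are analytic on all $G_n$-cosets.

Let $N$ be the unipotent radical of $P_\emptyset$. For split groups the next statement is due to Orlik and Schraen \cite[\S3]{OSc}, and variants appear in \cite{Br,AH}. We adapt their argument.

\begin{Proposition}\label{jacquet}
Let $M\in\Oa^\frp$ be simple, with $P$ maximal for $M$, and let $V$ be a smooth admissible $L_P$-representation. Then there is an $L_{P_\emptyset}$-equivariant isomorphism
$$H^0(N,\cF^G_P(M,V)')\simeq M^{\frn}\otimes_K(V_{N\cap L_P})'.$$
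\end{Proposition}

\begin{proof}
Let $N_P^-$ be the unipotent radical of the parabolic subgroup opposite to $P$, and let $y\neq0$ be a $\Qp$-rational vector in a root space of $\frn_P^-$. Then $y$ acts injectively on $M$. Otherwise it would act locally nilpotently, as $M$ is simple. The elements acting locally finitely on $M$ form a Lie subalgebra \cite[\S2]{Fe}. This subalgebra would contain the rational parabolic subalgebra generated by $\frp$ and $y$, contrary to the maximality of $P$.

A regular dominant cocharacter of $\bS$ defines a grading $M=\bigoplus_kM^{(k)}$ which is bounded above and has finite-dimensional pieces. Since $\frg_0$ is graded, $M_n$ embeds into $\prod_kM^{(k)}$. For $u\in N_P^-$, the element $\Ad(u^{-1})y$ is the sum of $y$ and of terms of lower degree. Looking at the top component of a vector, we see that it acts injectively on $M_n$. The embedding also shows that $M_n^\frn=M^\frn$.

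The algebra $C^\infty(G/P,K)$ acts on $\cF^G_P(M,V)$ by multiplication. So every linear form on this space has a support in $G/P$. Let $w\in G_0$ represent an element of the relative Weyl group, with $w\notin P$. Then $\Ad(w^{-1})\frn$ contains a vector $y$ as above. For $g=wu$ with $u\in N_P^-\cap G_0$, the element $\Ad(w)y\in\frn$ acts on $\delta_g\otimes M_n$ through $\Ad(u^{-1})y$, hence injectively. By \eqref{limit}, every $\frn$-invariant element of $\cF^G_P(M)'$ vanishes on the neighbourhood $w(N_P^-\cap G_0)P/P$ of $wP$.

A locally analytic section of $G\to G/P$ through $1$ identifies $\cF^G_P(M,V)$ with $\cF^G_P(M)\otimes V$, compatibly with the actions of $\frg$ and of $C^\infty(G/P,K)$. Let $\varphi\in\cF^G_P(M,V)'$ be $N$-invariant. By the previous paragraph, applied to the forms $\varphi(\,\cdot\otimes v)$, its support contains none of the points $wP\neq P$. The support is $N$-stable, so by the Bruhat decomposition it is contained in $\{P\}$. Thus each $\varphi(\,\cdot\otimes v)$ lies in $(\varprojlim M_n)^\frn=M^\frn$. This means that $\varphi$ belongs to the $P_\emptyset$-stable subspace $M^\frn\otimes V'$. Taking $N$-invariants there gives the claim.
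\end{proof}

\begin{Corollary}\label{factors}
The representations $S(\lambda,J)$ are strongly admissible and pairwise non-isomorphic. For $M\in\Oa^{\frp_I}$, the representation $\cF^G_{P_I}(M)$ has finite length, all its composition factors are among the $S(\lambda,J)$, and
\begin{equation}\label{mult}
[\cF^G_{P_I}(M):S(\lambda,J)]=\begin{cases}[M:L(\lambda)]&\text{if }I\subset J,\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{Corollary}

\begin{proof}
The space $R=L(\lambda)^\frn$ is the irreducible algebraic $L_{P_\emptyset}$-representation of highest weight $\lambda$. By Proposition \ref{jacquet}, the Lie algebra action on $H^0(N,S(\lambda,J)')$ determines $\lambda$. The group action then determines the Jacquet module of $v^{P_{I_\lambda}}_{P_J}$, and hence $J$.

By Frobenius reciprocity, $v^{P_{I_\lambda}}_{P_J}$ embeds into $i^{P_{I_\lambda}}_{P_\emptyset}(\chi)$ for a smooth character $\chi$. So $S(\lambda,J)$ embeds into $\Ind^G_{P_\emptyset}(R'\otimes\chi)$, and its dual is finitely generated over $D(G_0)$. The last assertions follow by applying the three properties of $\cF^G_P$ to a composition series of $M$.
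\end{proof}

\section{Local cohomology along compact families of subvarieties}

Fix an equivariant vector bundle $E$ on $X$. We use the same letter for its analytification. The aim of this section is to realize $\cF^G_P(H^q_Z(X,E))'$ as an Ext group of sheaves of $K$-vector spaces on $X^\ad$.

A quasi-compact open subset of $X^\ad$ is stable under a small affinoid subgroup of $\bG^\ad$. Hence its stabilizer in $G$ is open. For an open affinoid $\cV$, the Banach space $E(\cV)$ is a locally analytic representation of this stabilizer. For large $n$ it is a $U_n$-module, on which $D(G_n)$ acts through $U_n$. It also follows that $C\cdot Z^\ad$ is closed if $C\subset G$ is compact and $Z\subset X$ is a closed subvariety.

Let $H\subset G$ be an open subgroup. We call an $H$-equivariant sheaf of $K$-vector spaces on $X^\ad$ {\it smooth} if each of its sections over an open affinoid has an open stabilizer. The constant sheaf on a smooth representation is smooth, and smoothness passes to subsheaves, quotients and direct sums.

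\begin{Lemma}\label{structure}
For a bounded above complex $\cS^\bullet$ of smooth $H$-equivariant sheaves, the groups $\Ext^q(\cS^\bullet,E)$ are the cohomology of a complex of $D(H)$-modules. This complex is functorial in $\cS^\bullet$ and compatible with shifts and cones. If $\cW$ is an $H$-stable open subset with an $H$-stable affinoid covering, then the resulting module structure on $\Ext^q(K_\cW,E)=H^q(\cW,E)$ is the one given by the \v Cech complex. The same holds for the relative cohomology of a pair of such subsets.
\end{Lemma}

\begin{proof}
Consider presheaves on the ordered set of open affinoids. Sheafification is exact, so injective sheaves are injective presheaves. Since $E$ is acyclic on affinoids, an injective resolution of $E$ stays exact as a complex of presheaves. Thus $\Ext^q(\cS,E)$ may be computed in presheaves. By the bar resolution it is the cohomology of a complex with terms
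$$C^q(\cS)=\prod_{\cV_0\supset\dots\supset\cV_q}\Hom_K(\cS(\cV_0),E(\cV_q)).$$

Suppose first that $H$ is compact, and let $H'$ be the stabilizer of a chain. The corresponding factor is the projective limit of the locally analytic $H'$-representations $R'\otimes E(\cV_q)$, where $R$ runs through the finite-dimensional subrepresentations of $\cS(\cV_0)$. So it is a $D(H')$-module, and the product over the finite $H$-orbit of the chain is a $D(H)$-module. Each component of the differential involves finitely many factors and is linear over the distribution algebra of some open subgroup. Being $H$-equivariant, the differential is $D(H)$-linear. The same holds for the maps induced by morphisms of sheaves.

These structures are compatible with shrinking and conjugating $H$, which settles the case of non-compact $H$. For a complex of sheaves take the total complex. The last assertions follow by applying the construction to the \v Cech resolution of $K_\cW$ by sums of sheaves $K_\cV$ with $\cV$ affinoid.
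\end{proof}

Let $X_1\subset X_2$ be Zariski open in $X$. Put $Z=X_2\setminus X_1$ and $M=H^q_Z(X,E)=H^q(X_2,X_1;E)$. Consider quasi-compact open subsets $\cW_1\subset\cW_2$ with $\cW_j\subset X_j^\ad$. A finite affinoid covering makes $H^q(\cW_2,\cW_1;E)$ into a $U_n$-module for large $n$. Two coverings give the same structure after enlarging $n$. Likewise every restriction map and every connecting map is $U_n$-linear for large $n$. So the natural map on $M$ extends to
$$\theta:M_n\longrightarrow H^q(\cW_2,\cW_1;E).$$
Letting $n$ and the pair $(\cW_2,\cW_1)$ vary, we obtain a morphism of pro-vector spaces.

\begin{Proposition}\label{completion}
The $U(\frg)$-module $M$ is finitely generated, and $\theta$ is an isomorphism of pro-vector spaces.
\end{Proposition}

\begin{proof}
Since $U_n$ is flat over the noetherian ring $U(\frg)$, the long exact sequence of a pair reduces us to $X_1=\emptyset$. Now $X_2$ is a finite union of sets $X_f=\{f\ne0\}$, where $f\neq0$ is a section of an ample line bundle. As $X_f\cap X_{f'}=X_{ff'}$, the Mayer-Vietoris sequence and induction reduce us to $X_2=X_f$.

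Let $\frX$ be the flag scheme over $O_K$ with generic fibre $X$. Extend $E$ and the line bundle to vector bundles $\cE$ and $\cL$ on $\frX$, and scale $f$ so that $f\in H^0(\frX,\cL)$. Choose $n_0$ such that $p^{n_0}\frg_0$ preserves $\cO_\frX$ and $\cE$. Fix a finite affine covering of $\frX$ which trivializes $\cE$ and $\cL$.

On a member ${\rm Spec}\,A$ of the covering we regard $f$ as an element of $A$. By the theorems of Bernstein and Kashiwara \cite{Ka} there is an identity
\begin{equation}\label{bernstein}
\beta(s)f^s=R(s)f^{s+1}.
\end{equation}
Here $\beta\in\mathbb Z[s]$ is non-zero with only rational roots, and $R(s)$ is a polynomial in $s$ whose coefficients are differential operators on $A[1/p]$. Choose $k_0\geq0$ such that $\beta(-k)\ne0$ for all $k>k_0$ and all members of the covering.

Let $\cM$ be the direct image of $E|_{X_f}$ on $\frX$. For $n\ge n_0$ and $m\geq0$ we consider the subsheaves
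$$\cM_n=U_n^\circ\cdot(f^{-k_0}\cL^{k_0}\otimes\cE),\qquad\cN_m=\sum_{k\ge0}p^{mk}f^{-k}\cL^k\otimes\cE .$$
Both are $\cO_\frX$-modules, the first one by the Leibniz rule.

\smallskip
{\it Step 1: The two families define the same topology on $\cM$.} For a derivation $\xi$ of $A$ we have $p^m\xi(p^m/f)=-\xi(f)(p^m/f)^2$. So $\cN_m$ is stable under $p^{m+n_0}\frg_0$, and
$$p^{mk_0}\cM_n\subset\cN_m\quad\text{for } n\ge m+n_0 .$$

Conversely, fix $n$. We claim that $\cN_m\subset\cM_n$ for large $m$, and we check this on ${\rm Spec}\,A$. Let $\mathcal D_n$ be the ring of operators generated by $A$ and $p^n\frg_0$. By the Leibniz rule, the set of $\phi\in A[1/pf]$ with $\phi\cE\subset\cM_n$ is a $\mathcal D_n$-module. It contains $f^{-k_0}$. Since $\frg$ generates the tangent sheaf of $X$, we have $R(s)\in p^{-c}\mathcal D_n[s]$ for some $c\geq0$. Iterating \eqref{bernstein} gives
$$\Big(\prod_{k_0<j\le k}\beta(-j)\Big)f^{-k}\in p^{-ck}\,\mathcal D_nf^{-k_0}.$$
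The product has $p$-adic valuation $O(k)$. Indeed, let $a\ne0$ and $a'$ be coprime integers. Then $p^t$ divides $aj+a'$ for at most $k/p^t+1$ of the integers $j$ in question, and a non-zero value of $aj+a'$ has valuation $O(\log k)$. Hence, for large $m$, we have $p^{mk}f^{-k}\in\mathcal D_nf^{-k_0}$ for all $k$. This proves the claim. In particular $\cM_n[1/p]=\cM$.

\smallskip
{\it Step 2: The $U_n^\circ$-modules $H^q(\frX,\cM_n)$ are finitely generated.} Filter $\cM_n$ by applying the PBW filtration of $U_n^\circ$ to the generating sheaf. The steps of this filtration are coherent. The associated graded sheaf is a quotient of $\gr U_n^\circ\otimes_{O_K}(f^{-k_0}\cL^{k_0}\otimes\cE)$, so it is coherent on $\frX\times{\rm Spec}(\gr U_n^\circ)$. As $\frX$ is projective, $H^q(\frX,\gr\cM_n)$ is finitely generated over the polynomial ring $\gr U_n^\circ$. The same is then true for its subquotient $\gr H^q(\frX,\cM_n)$. The filtration is exhaustive and bounded below, and the assertion follows. Inverting $p$, we see that $M$ is finitely generated.

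\smallskip
{\it Step 3: Completion.} The \v Cech complex of $\cM_n$ is $p$-torsion free. By Step 2 the $p$-power torsion of its cohomology is bounded. So its $p$-adic completion has as cohomology the $p$-adic completion of $H^q(\frX,\cM_n)$. After inverting $p$, this is $M_n$.

The same operations applied to $\cN_m$ give the \v Cech complex of $E$ for an affinoid covering of $\cW(m)=\{|f|\ge|p|^m\}$. The sets $\cW(m)$ are cofinal among the quasi-compact open subsets of $X_f^\ad$. By Step 1 the two projective systems of completed complexes are isomorphic as pro-objects. The comparison maps from the first to the second are $U_n$-linear by continuity, so they induce $\theta$.
\end{proof}

Now let $\bP$ be a standard parabolic subgroup and $Z\subset X$ a closed $\bP$-stable subvariety. For $x\in X^\ad$, the set
$$Z(x)=\{gP\in G/P\mid x\in gZ^\ad\}$$
is compact. For a given $\phi\in C^\infty(G/P,K)$, vanishing on $Z(x)$ is an open condition on $x$. Hence the constant sheaf $C^\infty(G/P,K)$ has a quotient $\cS(P,Z)$ with stalks
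$$\cS(P,Z)_x=C^\infty(Z(x),K).$$
If $Z=Z'\setminus Z''$ is a difference of closed $\bP$-stable subvarieties $Z''\subset Z'$, we let $\cS(P,Z)$ be the kernel of the surjection $\cS(P,Z')\to\cS(P,Z'')$. All these sheaves are smooth and $G$-equivariant.

Evaluation at the base point of $G/P$ is a $P$-equivariant map $\cS(P,Z)\to K_{Z^\ad}$. It induces a map
$$\iota:H^q_Z(X,E)\longrightarrow\Ext^q(K_{Z^\ad},E)\longrightarrow\Ext^q(\cS(P,Z),E)$$
which commutes with $\frg$ and $P$. The source carries a compatible algebraic action of $\bP_K$ \cite{Ke}. So it belongs to $\Oa^\frp$ by Proposition \ref{completion}.

\begin{Theorem}\label{comparison}
The map $\iota$ extends uniquely to an isomorphism of $D(G)$-modules
$$\cF^G_P(H^q_Z(X,E))'\ \xrightarrow{\ \sim\ }\ \Ext^q(\cS(P,Z),E).$$
\end{Theorem}

\begin{proof}
Put $M=H^q_Z(X,E)$, $X_1=X\setminus Z'$ and $X_2=X\setminus Z''$. Exhaust $X_1^\ad$ and $X_2^\ad$ by increasing sequences of $P_0$-stable quasi-compact open subsets $\cW_{1,m}\subset\cW_{2,m}$. Choose integers $n=n(m)$ which increase so fast that the following holds: the group $H_n$ stabilizes the pair $(\cW_{2,m},\cW_{1,m})$ and a finite affinoid covering of it, and the maps
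$$\theta_m:M_n\to H^q(\cW_{2,m},\cW_{1,m};E)$$
are defined and compatible. They are $U_n$-linear and $P_0$-equivariant, hence $D(H_n)$-linear.

Consider the smooth $G_0$-equivariant sheaves
$$\cS_m=\bigoplus_{g\in G_0/H_n}K_{g(\cW_{2,m}\setminus\cW_{1,m})}.$$
We claim that pullback of functions along $G/P=G_0/P_0\to G_0/H_n$ gives $\varinjlim\cS_m\simeq\cS(P,Z)$. If $Z$ is closed, we may take $\cW_{2,m}=X^\ad$. The stalk of $\cS_m$ at $x$ is then the space of functions on the finite set $\{gH_n\mid x\notin g\cW_{1,m}\}$, and the projective limit of these sets is $Z(x)$. The general case follows by taking kernels.

By Lemma \ref{structure} we have
$$\Ext^q(\cS_m,E)=\bigoplus_{g\in G_0/H_n}\delta_g\otimes H^q(\cW_{2,m},\cW_{1,m};E)$$
as $D(G_0)$-modules. The kernels and cokernels of the $\theta_m$ form pro-zero systems by Proposition \ref{completion}. They remain so after induction from $H_n$ to $G_0$. Thus $(\Ext^q(\cS_m,E))_m$ is pro-isomorphic to the system in \eqref{limit}. In particular its $\varprojlim^1$ vanishes, for every $q$. The Milnor sequence now gives $D(G_0)$-linear isomorphisms
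$$\cF^G_P(M)'\simeq\varprojlim_m\Ext^q(\cS_m,E)\simeq\Ext^q(\cS(P,Z),E).$$
By construction the composite restricts to $\iota$ on $M$. So $\iota$ is $U(\frg,P_0)$-linear. Being $P$-equivariant, it is $U(\frg,P)$-linear. Its $D(G)$-linear extension to $D(G)\otimes_{U(\frg,P)}M$ coincides with the above isomorphism, because $M$ generates this module over $D(G_0)$.
\end{proof}

\section{The cohomology of period domains}

We turn to the theorem of the introduction. For $I\subset I'$, pullback along $G/P_I\to G/P_{I'}$ defines a map $\cS(P_{I'},Y_{I'})\to\cS(P_I,Y_I)$. With the simplicial signs given by an ordering of $\Delta$ we obtain a complex $\cS^\bullet$ with
$$\cS^k=\bigoplus_{|\Delta\setminus I|=k}\cS(P_I,Y_I).$$
Note that $\cS^0$ is the constant sheaf $K$. This is Orlik's fundamental complex \cite{O1}, formed in the analytic topology.

\begin{Proposition}\label{fundamental}
The sequence $0\to K_\cX\to\cS^0\to\cS^1\to\dots\to\cS^{|\Delta|}\to0$ is exact.
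\end{Proposition}

A proof in the form needed here is given in the appendix.

\begin{Theorem}\label{admissible}
There is a spectral sequence of coadmissible $D(G)$-modules
$$E_1^{-k,q}=\bigoplus_{|\Delta\setminus I|=k}\cF^G_{P_I}(H^q_{Y_I}(X,E))'\ \Longrightarrow\ H^{q-k}(\cX,E).$$
The natural topology of $H^i(\cX,E)$ is its canonical Fr\'echet topology as a coadmissible module. Its dual is strongly admissible and of finite length, with composition factors among the $S(\lambda,J)$.
\end{Theorem}

\begin{proof}
By Proposition \ref{fundamental} we have $H^i(\cX,E)=\Ext^i(\cS^\bullet,E)$. The stupid filtration of $\cS^\bullet$ yields a spectral sequence. It is $D(G)$-linear by Lemma \ref{structure}, and its first page is given by Theorem \ref{comparison}. Hence all later pages and the abutment are coadmissible. By Corollary \ref{factors}, the module $H^i(\cX,E)$ is a finite successive extension of modules $S(\lambda,J)'$. In particular it is finitely generated over $D(G_0)$.

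The natural topology is defined by the \v Cech complex $\check C^\bullet$ of a countable affinoid covering of $\cX$, which we may take to be $G_0$-stable. This is a complex of Fr\'echet spaces with a separately continuous action of $D(G_0)$. Choose cocycles which represent $r$ generators of $H^i(\cX,E)$. Together with the differential they define a continuous surjection from $D(G_0)^r\oplus\check C^{i-1}$ onto the space of cocycles. It is open by the open mapping theorem. So $D(G_0)^r\to H^i(\cX,E)$ is a topological quotient map. Its kernel is coadmissible, hence closed, and the quotient topology is the canonical one \cite[\S3]{ST2}.
\end{proof}

\begin{Theorem}\label{main}
For every $i$, every $L(\lambda)\in\Oa^{\frp_\emptyset}$ and every $J\subset I_\lambda$ we have
$$[H^i(\cX,E)':S(\lambda,J)]=[H^{\,i+|\Delta\setminus J|}_{Z_J}(X,E):L(\lambda)].$$
\end{Theorem}

\begin{proof}
Consider the abelian category of coadmissible $D(G)$-modules of finite length. Call an object negligible if $S(\lambda,J)'$ is not one of its composition factors. Such objects form a Serre subcategory.

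Suppose that we are given a map of bounded complexes whose terms are finite sums of sheaves $\cS(P,Z)$. Assume that on each term it induces isomorphisms on all $\Ext^q(-,E)$ modulo negligible objects. Comparing spectral sequences, we see that the same holds for the Ext groups of the complexes. We apply this remark twice.

First, the summands $\cS(P_I,Y_I)$ with $I\subset J$ form a subcomplex $\cS_J^\bullet\subset\cS^\bullet$. For $I\not\subset J$, the modules
$$\Ext^q(\cS(P_I,Y_I),E)=\cF^G_{P_I}(H^q_{Y_I}(X,E))'$$
are negligible by \eqref{mult}. So we may replace $\cS^\bullet$ by $\cS_J^\bullet$.

Secondly, let $\cT_J^\bullet$ be the complex obtained from $\cS_J^\bullet$ by replacing each $\cS(P_I,Y_I)$ by $\cS(P_\emptyset,Y_I)$. Pullback of functions gives a map $\cS_J^\bullet\to\cT_J^\bullet$ which commutes with evaluation at the base points. Put $M=H^q_{Y_I}(X,E)$. By Theorem \ref{comparison}, the map induced on $\Ext^q(-,E)$ of the summands with index $I$ is the natural surjection
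$$D(G)\otimes_{U(\frg,P_\emptyset)}M\longrightarrow D(G)\otimes_{U(\frg,P_I)}M .$$
Since $I\subset J$, formula \eqref{mult} says that $S(\lambda,J)'$ has the same multiplicity on both sides. So the kernel is negligible, and we may replace $\cS_J^\bullet$ by $\cT_J^\bullet$.

For $I\subsetneq J$ we have $Y_I=\bigcap_{\alpha\in J\setminus I}Y_{J\setminus\{\alpha\}}$. Moreover $Z_J=Y_J\setminus Y'$, where $Y'=\bigcup_{\alpha\in J}Y_{J\setminus\{\alpha\}}$. Thus the stalk of $\cT_J^\bullet$ at $x$ begins with $C^\infty(Y_J(x),K)$ in degree $|\Delta\setminus J|$. It continues with the Mayer-Vietoris resolution of $C^\infty(Y'(x),K)$ for the covering of the profinite set $Y'(x)\subset G/P_\emptyset$ by the closed subsets $Y_{J\setminus\{\alpha\}}(x)$. Hence $\cT_J^\bullet$ is a resolution of $\cS(P_\emptyset,Z_J)$ placed in degree $|\Delta\setminus J|$. By Theorem \ref{comparison},
$$\Ext^i(\cT_J^\bullet,E)=\cF^G_{P_\emptyset}\big(H^{\,i+|\Delta\setminus J|}_{Z_J}(X,E)\big)'.$$
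A last application of \eqref{mult} finishes the proof.
\end{proof}

Let us make the right hand side more explicit. Let $W_Q$ be the Weyl group of $\bQ$, and let $W^Q$ be the set of shortest representatives of $W/W_Q$. For $w\in W^Q$, the cell $C_w$ is a coordinate subspace of dimension $\ell(w)$ in the $w$-translate of the opposite big cell. So its local cohomology is concentrated in degree $d-\ell(w)$. Consequently $H^\ast_{Z_J}(X,E)$ is the cohomology of the Cousin complex \cite{Ke}, whose term of degree $q$ is
\begin{equation}\label{cousin}
\bigoplus_{\substack{w\in W^Q,\ I(w)=J\\ \ell(w)=d-q}}H^q_{C_w}(X,E).
\end{equation}

Every irreducible equivariant bundle can be written as $\omega_X\otimes E_\nu$. Here $\omega_X$ is the canonical bundle, and the fibre of $E_\nu$ at the base point is the irreducible $\bQ$-representation $V_Q(\nu)$ of highest weight $\nu$. We write $M(\nu)$ for the Verma module and $w\cdot\nu$ for the dot action.

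\begin{Corollary}\label{euler}
For $E=\omega_X\otimes E_\nu$ we have
$$\sum_i(-1)^{i+d-|\Delta|}\,[H^i(\cX,E)':S(\lambda,J)]=\sum_{\substack{w\in W\\ I(w)=J}}(-1)^{\ell(w)+|J|}\,[M(w\cdot\nu):L(\lambda)].$$
If all cells of $Z_J$ have the same dimension $e$, then only $i=d-e-|\Delta\setminus J|$ contributes.
\end{Corollary}

\begin{proof}
Let $w\in W^Q$, and let $\gamma$ run through the roots of the unipotent radical of $\bQ$. Counting monomials on the above affine chart gives the first equality in
$$\ch H^{d-\ell(w)}_{C_w}(X,E)=(-1)^{\ell(w)}\,w\Big(\frac{\ch V_Q(\nu)}{\prod_\gamma(1-e^{-\gamma})}\Big)=\sum_{y\in W_Q}(-1)^{\ell(y)}\ch M(wy\cdot\nu).$$
The second one is Weyl's character formula. Since $I(wy)=I(w)$, both assertions follow from Theorem \ref{main} and \eqref{cousin}.
\end{proof}

For split $\bG$, dominant $\nu$ and the support of $w$ in place of $I(w)$, the right hand side is the sum found in \cite[\S4]{OSc} for the Steinberg representation.

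Put $r=|\Delta\setminus I(1)|$. This is the semisimple $\Qp$-rank of $\bG$, unless $\mu$ is trivial on an isotropic simple factor of the adjoint group.

\begin{Corollary}
We have $H^i(\cX,E)=0$ for all $i>d-r$ and all equivariant bundles $E$. This bound is attained: the smooth representation $v^G_{P_{I(1)}}$ occurs exactly once in $H^{d-r}(\cX,\omega_X)'$.
\end{Corollary}

\begin{proof}
We have $I(1)\subset I(w)$ for all $w$. If $\alpha\in I(w)\setminus I(1)$, then $w$ does not fix $\varpi_\alpha$. So a reduced expression of $w$ contains the reflection in a simple root above $\alpha$. Hence $\ell(w)\ge|I(w)|-|I(1)|$. By \eqref{cousin}, the module $H^q_{Z_J}(X,E)$ vanishes for $q>d-|J|+|I(1)|$. The first claim now follows from Theorem \ref{main}.

The subvariety $Z_{I(1)}=Y_{I(1)}$ is closed and contains the point $C_1$. The Cousin complexes give surjections
$$H^d_{C_1}(X,\omega_X)\to H^d_{Z_{I(1)}}(X,\omega_X)\to H^d(X,\omega_X)=L(0).$$
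The first module has the character of a generalized Verma module of highest weight $0$, so it contains $L(0)$ once.
\end{proof}

The same method gives the de Rham analogue of the $\ell$-adic formula in \cite{O1}.

\begin{Corollary}
The $D(G)$-module $H^i_{\rm dR}(\cX)$ is coadmissible of finite length. Its composition factors, counted with multiplicity, are the duals of the representations $v^G_{P_{I(w)}}$ for those $w\in W^Q$ which satisfy $2(d-\ell(w))-|\Delta\setminus I(w)|=i$.
\end{Corollary}

\begin{proof}
The differentials of $\Omega^\bullet_X$ are continuous and equivariant. So Lemma \ref{structure} holds with $\Omega_X^\bullet$ in place of $E$. Proposition \ref{completion} extends by the stupid filtration and the five lemma. For a locally closed union $Z$ of cells, the dimension of $H^q_Z(X,\Omega_X^\bullet)$ is the number of cells of codimension $q/2$ in $Z$. Both $\frg$ and any parabolic subgroup stabilizing $Z$ act trivially on this space. The proofs of Theorems \ref{comparison}, \ref{admissible} and \ref{main} now apply without change.
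\end{proof}

\begin{Example}
a) Let $\bG=\GL_{d+1}$ and $\mu=(1,0,\dots,0)$, so that $\cX$ is the Drinfeld half space. Then $Z_J$ is empty unless $J=\{\alpha_1,\dots,\alpha_e\}$ for some $0\le e\le d$, in which case it is the cell of dimension $e$. All cohomology lies in degree $0$, as it must. Corollary \ref{euler} gives each multiplicity in closed form.

b) Let $\bG=\GL_4$ and $\mu=(1,1,0,0)$, so that $X$ is the Grassmannian of planes in $K^4$. Here $d=4$ and $r=3$. Label the cells $C_{jk}$ by the positions of the two non-zero entries of $w\mu$, and identify $\Delta$ with $\{1,2,3\}$. The non-empty sets $Z_J$ are
$$Z_\emptyset=C_{12},\quad Z_{\{2\}}=C_{13},\quad Z_{\{2,3\}}=C_{14},\quad Z_{\{1,2\}}=C_{23},\quad Z_\Delta=C_{24}\cup C_{34}.$$
The closures of the first four cells are a point, a line and two planes. Take $E=\cO_X$, and let $L_{jk}$ be the local cohomology of $\cO_X$ along the closure of $C_{jk}$. By the theorems of Kashiwara and of Beilinson and Bernstein, these four modules are simple. The maximal parabolic subgroup of each is the stabilizer of its support.

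The local cohomology along $C_{13}$ has the factors $L_{13}$ and $L_{12}$. Along $C_{14}$ it has the factors $L_{14}$ and $L_{13}$, and along $C_{23}$ the factors $L_{23}$ and $L_{13}$. In each case the second factor violates the condition $J\subset I_\lambda$. The only finite-dimensional factor of $H^\ast(Z_\Delta,\cO_X)$ is given by the constants. We conclude that $H^0(\cX,\cO)=K$, and that $H^1(\cX,\cO)'$ has length four, with factors
$$\cF^G_{P_{\{1,3\}}}\big(L_{12},v^{P_{\{1,3\}}}_{P_\emptyset}\big),\qquad\cF^G_{P_{\{2\}}}(L_{13}),\qquad\cF^G_{P_{\{2,3\}}}(L_{14}),\qquad\cF^G_{P_{\{1,2\}}}(L_{23}).$$
\end{Example}

\section{Appendix}

It remains to prove Proposition \ref{fundamental}. The convexity argument below is the one of \cite{O1,DOR} and goes back to Mumford. We use it in a quantitative form, which permits the passage to locally constant cochains.

By a chain on a semi-simplicial set we mean an element of its augmented integral chain complex. Its norm is the sum of the absolute values of its coefficients.

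\begin{Lemma}\label{filling}
Let $T=\varprojlim_nT_n$ be the limit of a sequence of finite semi-simplicial sets of bounded dimension. Suppose that for every $c$ there is a $c'$ such that each cycle of norm $\le c$ on $T$ is the boundary of a chain of norm $\le c'$. Then the augmented complex of locally constant $K$-valued cochains on $T$ is exact.
\end{Lemma}

\begin{proof}
The cycles of norm $\le c$ on $T_n$ form a finite set. A compatible system of such cycles has supports of bounded size, so it comes from a cycle of norm $\le c$ on $T$. Hence for given $c$ and $n$ there is an $n'\ge n$ with the following property: the image in $T_n$ of any cycle of norm $\le c$ on $T_{n'}$ lifts to a cycle of norm $\le c$ on $T$. This image therefore bounds a chain of norm $\le c'$.

We show by induction on $q$ that there is a constant $c_q$ such that the following holds for every $n$. There are $m\ge n$ and maps $s:C_j(T_m)\to C_{j+1}(T_n)$, $j\le q$, of operator norm $\le c_q$, such that $\partial s+s\partial$ equals the projection $\pi$ in degrees $\le q$.

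For $q=-2$ there is nothing to show. For the step from $q$ to $q+1$, put $c=1+(q+2)c_q$ and choose $n'$ as above. Apply the induction hypothesis to $n'$. For a simplex $\sigma$ of dimension $q+1$ in $T_m$, the chain $\pi\sigma-s\partial\sigma$ is a cycle of norm $\le c$ on $T_{n'}$. Define $s\sigma$ to be a chain of norm $\le c'$ whose boundary is the image of this cycle in $T_n$. In lower degrees compose $s$ with the projection to $T_n$. This completes the induction.

So for large $m$ the projection from $T_m$ to $T_n$ is null-homotopic on chains. The complex of locally constant cochains is the inductive limit of the cochain complexes of the $T_n$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fundamental}]
We check exactness on stalks. At a point of $\cX$ all $\cS^k$ with $k>0$ vanish, and there is nothing to prove. Let $x\notin\cX$. Since $Y_I=\bigcap_{\alpha\notin I}Y_{\Delta\setminus\{\alpha\}}$, the sets $Y_I(x)\subset G/P_I$, $I\ne\Delta$, form a non-empty full subcomplex $T_x$ of the Tits building of $G$. It is the limit of its images in the finite quotients of the building by the groups $G_n$. The stalk $\cS^\bullet_x$ is its augmented complex of locally constant cochains. We verify the hypothesis of Lemma \ref{filling}.

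We may assume that $\bG$ is semisimple. Choose an inner product on $X_\ast(\bT_K)_{\mathbb Q}$ which is invariant under $W$ and under the Galois group. Embed $X$ into the projective space of the representation of highest weight $a(\mu,\cdot)$, for a suitable integer $a>0$. For a cocharacter $\eta$ of $\bG$ defined over $\Qp$, let $h(\eta)$ be the smallest weight of $\eta$ which occurs in a vector spanning the line $x$. This number does not change if $\eta$ is conjugated by an element of its own parabolic subgroup. So $h$ extends to a positively homogeneous function on the cone over the Tits building.

On each apartment $h$ is a minimum of linear forms, hence concave. If $\eta\in X_\ast(\bS)$ is dominant and $g^{-1}x\in C_w^\ad$, then $h(g\eta g^{-1})=a(w\mu,\eta)$. Thus $h$ is linear on each chamber. For the relative fundamental coweight $\eta$ belonging to $\alpha$, the number $(w\mu,\eta)$ is a positive multiple of $\langle w\mu,\varpi_\alpha\rangle$. Hence the vertices of $T_x$ are exactly those at which $h$ is positive.

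Fix a point $\xi\neq0$ on the ray of such a vertex. A cycle of norm $\le c$ on $T_x$ is supported in a union $A$ of at most $c$ apartments containing $\xi$. The segment from a point to $\xi$ does not depend on the apartment in which it is drawn. By concavity, the subset $\{h>0\}$ of the cone over $A$ is star-shaped with respect to $\xi$, and so it is contractible. Shrinking to zero the coordinates at the vertices with $h\le0$ does not decrease $h$. This retracts $\{h>0\}$ by deformation onto the punctured cone over $T_x\cap A$.

Therefore $T_x\cap A$ is contractible, and our cycle is a boundary in it. The number of simplices of $T_x\cap A$ is bounded in terms of $c$. Up to isomorphism there are only finitely many pairs consisting of such a complex and a cycle of norm $\le c$ on it. This gives the constant $c'$.
\end{proof}

\end{document}
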